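\documentclass[12pt]{article}

\usepackage[margin=1.20in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathscr M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\uphi}{\underline{\phi}}

\begin{document}

\title{\textbf{Global classification for $\det D^2v=f(v)$: a sharp criterion and the endpoint exponent}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq2$ and let $f$ be an arbitrary nonnegative Borel function. We prove that every convex entire solution of
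\[
\det D^2v=f(v)
\]
with bounded sublevel sets is radial up to an affine change of variables, provided that $\int^\infty t^{n-1}f(t)\,\ud t=\infty$. The condition is sharp for each $f$: if it fails and one such solution exists, then one exists that is not affinely radial. For $f(t)=t^q$, this extends the symmetry theorem of Jin--Mooney--Sen--Tu--Xiong from $0<q<n$ to $-n\leq q<n$, and the theorem is false for $q<-n$. The proof traps their monotone quantity between the volume product and the affine isoperimetric ratio of the sublevel sets. We also classify all nonnegative convex entire solutions at the endpoint $q=n$, where a nonradial solution with empty coincidence set appears.
\end{abstract}

\section{Introduction}

For $n\geq2$, we call a convex function $v$ on $\R^n$ \emph{coercive} if its sublevel sets are bounded, and \emph{affinely radial} if
\[
v(x)=\phi(|A(x-b)|)
\]
for some function $\phi$, some $A\in SL(n)$ and some $b\in\R^n$.

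Given a Borel function $f:\R\to[0,\infty)$, we consider convex solutions of
\begin{equation}\label{eq:main}
\det D^2v=f(v)\qquad\text{in }\R^n.
\end{equation}
The equation means that the measure $\M_v(E)=|\partial v(E)|$ has density $f(v)$. We assume no smoothness or strict convexity of $v$.

\begin{Theorem}\label{thm:main}
Let $n\geq2$ and let $f\geq0$ be a Borel function for which \eqref{eq:main} has a coercive convex solution. Then all coercive convex solutions of \eqref{eq:main} are affinely radial if and only if
\begin{equation}\label{eq:div}
\int_T^\infty t^{n-1}f(t)\,\ud t=\infty\qquad\text{for every }T>0.
\end{equation}
Moreover, a coercive convex solution is globally Lipschitz exactly when \eqref{eq:div} fails.
\end{Theorem}

For $f\equiv1$, the symmetry statement is the theorem of J\"orgens, Calabi and Pogorelov \cite{Jorgens,Calabi,Pogorelov}. The closest earlier result is due to Jin--Mooney--Sen--Tu--Xiong \cite[Theorem~1.1 and Remark~3.5]{JMSTX}. They proved affine radial symmetry of nonnegative solutions with bounded coincidence set $\{v=0\}$ when
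\[
\lambda t^q\leq f(t)\leq\Lambda t^q\quad\text{for }t>0,\qquad 0\leq q<n.
\]
In the plane, Mooney--Sen \cite[Theorem~1.2]{MS} had allowed $-2<q<2$ for solutions with an isolated minimum. These solutions are all coercive, so Theorem~\ref{thm:main} contains both symmetry results. It also allows $f$ to vanish on intervals, to be locally unbounded, and to oscillate between different growth rates. In the other direction, nonradial solutions with prescribed gradient image were known for particular $f$, such as $e^{-t}$ \cite{BB,CK} and $t^q$ with $q<-n-1$ \cite{Klartag}.

For powers we obtain the exact lower threshold.

\begin{Corollary}\label{cor:power}
Let $-n\leq q<n$. Every convex solution of
\begin{equation}\label{eq:power}
\det D^2v=v^q\chi_{\{v>0\}},\qquad v\geq0,\qquad\text{in }\R^n
\end{equation}
with bounded (possibly empty) coincidence set is affinely radial. For each $q<-n$, there are positive convex solutions that are not.
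\end{Corollary}

Theorem~\ref{thm:main} rests on two integral inequalities. Let $v$ be coercive with $v(0)=\min v=m$. For $s>m$, put
\[
K_s=\{v\leq s\},\qquad r(s)=|K_s|^{1/n},\qquad M(s)=\M_v(K_s),\qquad Q(s)=n^{n+1}M(s)\,r'(s)^n,
\]
where $r'$ is the right derivative of the concave function $r$. The quantity $Q$ was introduced in \cite{MS} for $n=2$ and in \cite{JMSTX} for all $n$. For a convex body $K$ with affine surface area $\operatorname{as}(K)$ and polar body $K^\circ$, put
\[
\cI(K)=\frac{\operatorname{as}(K)^{n+1}}{|K|^{n-1}},\qquad \cP(K)=n^{n+1}|K|\,|K^\circ|,\qquad c_n=n^{n+1}|B_1|^2.
\]

\begin{Theorem}\label{thm:ineq}
Let $v$ be a coercive convex solution of \eqref{eq:main} with $v(0)=\min v=m$. Then $Q$ is nonincreasing, and for every $s>m$,
\begin{align}
\frac{M(s)}{Q(s)}&\geq\int_m^s\frac{M'(t)}{\cI(K_t)}\,\ud t,\label{eq:upper}\\
\frac{r(s)}{\cP(K_s)^{1/n}}&\geq\int_m^s\frac{r'(t)}{Q(t)^{1/n}}\,\ud t.\label{eq:lower}
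\end{align}
In particular $Q\leq c_n$. If $Q\equiv c_n$, then $v$ is affinely radial.
\end{Theorem}

For strictly convex $C^1$ solutions and locally bounded $f$, the monotonicity, the bound $Q\leq c_n$ and its equality case are in \cite[Theorem~1.2 and Lemma~2.2]{JMSTX}, and \eqref{eq:upper} is implicit in the proofs there. We follow that computation and remove its regularity hypotheses. The new ingredients are \eqref{eq:lower} and the way it combines with \eqref{eq:upper}. If $r$ and $M$ both tend to infinity, then
\[
\limsup_{s\to\infty}\cP(K_s)\leq\lim_{s\to\infty}Q(s)\leq\limsup_{s\to\infty}\cI(K_s).
\]
But $\cI\leq\cP$, with equality only for centered ellipsoids, and this forces $Q\equiv c_n$. The proof in \cite{JMSTX} needs a compact family of rescaled solutions, which is where the power bounds on $f$ enter. We need only compactness of convex bodies.

We next turn to the upper endpoint in \eqref{eq:power}. For $0\leq q<n$, solutions with unbounded coincidence set were classified by Jin--Tu--Xiong \cite{JTX}. For $q>n$ there are no positive entire convex solutions; see \cite[Theorem~1.3]{DWZ}. This leaves $q=n$, where an empty coincidence set no longer implies coercivity. Write $x=(x',x_n)$, and let $\Phi$ be the solution of
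\begin{equation}\label{eq:radial}
\Phi'(r)^n=n\int_0^r\tau^{n-1}\Phi(\tau)^n\,\ud\tau,\qquad \Phi'\geq0,\qquad\Phi(0)=1.
\end{equation}

\begin{Theorem}\label{thm:endpoint}
Let $n\geq2$ and let $v\not\equiv0$ be a nonnegative convex solution of $\det D^2v=v^n$ in $\R^n$. After a volume-preserving affine change of variables, either
\[
v(x)=a\,\Phi(|x|)\quad\text{for some }a>0,\qquad\text{or}\qquad v(x)=\exp\Bigl(\tfrac12|x'|^2-x_n\Bigr).
\]
\end{Theorem}

Theorem~\ref{thm:main} covers the coercive solutions. For the others, we show that the level sets of $\log v$ blow down to an ancient affine normal flow, which is a paraboloid by Loftin--Tsui \cite{LT}. Blow-downs of level-set equations were used to study ancient flows by Wang \cite{Wang} and Chen \cite{Chen}. We return to unit scale by an improvement of flatness in the manner of Savin \cite{Savin}, which has to be uniform as the equation degenerates from elliptic to parabolic. In place of a Harnack inequality, we use that the level-set graph and its Legendre transform satisfy opposite inequalities for one constant-coefficient operator. We do not classify non-coercive solutions for general $f$.

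Section~\ref{sec:ineq} contains the proof of Theorem~\ref{thm:ineq}. Theorem~\ref{thm:main} and Corollary~\ref{cor:power} are proved in Section~\ref{sec:global}, and Theorem~\ref{thm:endpoint} in Section~\ref{sec:endpoint}.

\section{Proof of the integral inequalities}\label{sec:ineq}

For a convex body $K$, let $h_K$ be its support function, $S_K$ its surface area measure, and $\rho_K$ the density of the absolutely continuous part of $S_K$. Then
\[
n|K|=\int_{\Sn}h_K\,\ud S_K,\qquad n|K^\circ|=\int_{\Sn}h_K^{-n}\,\ud\theta,\qquad \operatorname{as}(K)=\int_{\Sn}\rho_K^{n/(n+1)}\,\ud\theta.
\]
In the second formula we assume $0\in K$; the integral is finite only if $0\in\operatorname{int}K$. Both $\cI$ and $\cP$ are $GL(n)$-invariant. The functional $\cI$ is upper semicontinuous for Hausdorff convergence, and $\cI\leq c_n$ with equality exactly for ellipsoids; see \cite{Lutwak} and \cite[Section~10.5]{Schneider}. The following comparison is also classical.

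\begin{Lemma}\label{lem:petty}
If $0\in\operatorname{int}K$, then $\cI(K)\leq\cP(K)$, and equality implies that $K$ is an ellipsoid.
\end{Lemma}

\begin{proof}
By H\"older's inequality,
\[
\operatorname{as}(K)^{n+1}\leq\Bigl(\int h_K\rho_K\,\ud\theta\Bigr)^n\int h_K^{-n}\,\ud\theta\leq n^{n+1}|K|^n|K^\circ|.
\]
Equality forces $\ud S_K=c\,h_K^{-n-1}\ud\theta$ with $c>0$. A body with this property is an ellipsoid by the theorem of Blaschke, Deicke and Petty \cite[Theorem~10.5.1]{Schneider}.
\end{proof}

Let $v$ be as in Theorem~\ref{thm:ineq}. Write $V(s)=|K_s|$ and $h(\theta,s)=h_{K_s}(\theta)$. The functions $h(\theta,\cdot)$ and $r$ are concave and strictly increasing on $[m,\infty)$. The right derivative $w=h_s$ is locally bounded between positive constants on $\Sn\times(m,\infty)$. The interior of $K_m$ has subgradient image contained in $\{0\}$ and its boundary is Lebesgue null, so $\M_v(K_m)=0$. Hence
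\begin{equation}\label{eq:M}
M(s)=\int_m^sf(t)V'(t)\,\ud t.
\end{equation}

\begin{Lemma}\label{lem:flow}
The following hold.
\begin{enumerate}
\item[(i)] $nM(s)=\int_{\Sn}w(\theta,s)^{-n}\,\ud\theta>0$ for all $s>m$.
\item[(ii)] For almost every $s$ with $f(s)>0$, the measure $S_{K_s}$ has a density $\rho(\cdot,s)$, and $V'(s)=\int_{\Sn}\rho w\,\ud\theta$.
\item[(iii)] For almost every $\theta$, the function $w(\theta,\cdot)$ is locally absolutely continuous and $w_s=-f(s)\rho\,w^{n+2}$ almost everywhere. The right side is read as zero where $f(s)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $\lambda>0$,
\[
\sup_x\bigl(\lambda\theta\cdot x-v(x)\bigr)=\sup_{t\geq m}\bigl(\lambda h(\theta,t)-t\bigr).
\]
Thus $\lambda\theta\in\partial v(K_s)$ exactly when the concave function on the right has a maximum point in $[m,s]$, that is, when $\lambda w(\theta,s)\leq1$. This gives (i).

At points of differentiability of $v$ in $\{v>m\}$, define $\Gamma=(Dv/|Dv|,v)$. If $\Gamma(x)=(\theta,s)$, then $x\cdot\theta=h(\theta,s)$, and $s$ maximizes $h(\theta,t)/w(\theta,s)-t$. Hence $\theta/w(\theta,s)\in\partial v(x)$, and $|Dv(x)|=1/w(\theta,s)$. By the coarea formula, $\Gamma$ pushes Lebesgue measure forward to $w\,\ud S_{K_s}\ud s$. In particular $V'=\int w\,\ud S_{K_s}$ almost everywhere, and the push-forward of $\M_v$ is
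\begin{equation}\label{eq:mu1}
\mu=f(s)\,w\,\ud S_{K_s}(\theta)\,\ud s.
\end{equation}
Since $\M_v$ is absolutely continuous, the points where $v$ is not differentiable have a null subgradient image. The vectors that are subgradients at two different points also form a null set. The description of $\partial v(K_s)$ therefore gives, for Borel $A\subset\Sn$ and $m<a<b$,
\begin{equation}\label{eq:mu2}
\mu(A\times(a,b])=\frac1n\int_A\bigl(w(\theta,b)^{-n}-w(\theta,a)^{-n}\bigr)\,\ud\theta.
\end{equation}

We claim that $\mu$ is absolutely continuous. Almost everywhere, $v$ has an Alexandrov Hessian, which is the approximate differential of $Dv$, and $\det D^2v=f(v)$; see \cite[Section~4]{McCann97}. Hence $D^2v>0$ at $\M_v$-almost every point. At such a point the approximate differential of $\Gamma$ is injective. Indeed, a vector $\xi$ in its kernel is orthogonal to $Dv$ while $D^2v\,\xi$ is parallel to $Dv$, so $\xi\cdot D^2v\,\xi=0$. Up to a null set, $\{v>m\}$ is a countable union of measurable sets on which $\Gamma$ is Lipschitz \cite[3.1.8]{Federer}. By the area formula, the preimage under $\Gamma$ of a null set is $\M_v$-null, as claimed.

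Write $\mu=g\,\ud\theta\,\ud s$. By \eqref{eq:mu1}, $f(s)w\,\ud S_{K_s}=g\,\ud\theta$ for almost every $s$, which proves (ii) with $g=f\rho w$. By \eqref{eq:mu2}, for almost every $\theta$ we have $w(\theta,b)^{-n}-w(\theta,a)^{-n}=n\int_a^bg\,\ud s$ for all rational $a,b$. Monotonicity of $w$ extends this to all $a,b$, which proves (iii).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:ineq}}]
The function
\[
Y=\frac MQ=\frac1{n^{n+1}(r')^n}=\frac{V^{n-1}}{n(V')^n}
\]
is positive and nondecreasing. Consider a height $s$ with $f(s)>0$ at which Lemma~\ref{lem:flow}(ii) holds, $r''$ exists, $M'=fV'$, and the equation for $w_s$ holds for almost every $\theta$. This includes almost every height with $f(s)>0$. Put $W=\int\rho^2w^{n+2}\,\ud\theta$. Minkowski's first inequality reads
\[
n\,r(s)^{n-1}r(t)\leq\int_{\Sn}h(\theta,t)\rho(\theta,s)\,\ud\theta,
\]
with equality at $t=s$. Take symmetric second differences in $t$ at $s$. Those of $h$ are nonpositive, so Fatou's lemma gives $nr^{n-1}r''\leq\int w_s\rho\,\ud\theta=-fW$. Since $Y'/Y=-nr''/r'$, we obtain
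\begin{equation}\label{eq:Yprime}
Y'\geq M'\,\frac{V^{n-1}W}{(V')^{n+2}}.
\end{equation}
The Cauchy--Schwarz and H\"older inequalities, applied to $V'=\int\rho w\,\ud\theta$, give
\begin{equation}\label{eq:two}
(V')^2\leq nMW,\qquad (V')^{n+2}\leq\operatorname{as}(K_s)^{n+1}W.
\end{equation}
Consequently,
\begin{equation}\label{eq:Ytwo}
Y'\geq\frac{M'}Q,\qquad Y'\geq\frac{M'}{\cI(K_s)}.
\end{equation}
Almost everywhere on $\{f=0\}$ we have $M'=0$, and \eqref{eq:Ytwo} is trivial with the convention $0/0=0$.

The first inequality in \eqref{eq:Ytwo} says $(\log Y)'\geq(\log M)'$ almost everywhere. As $\log Y$ is nondecreasing and $\log M$ is locally absolutely continuous, $Q=M/Y$ is nonincreasing. Integrating the second inequality gives \eqref{eq:upper}, and then $\cI\leq c_n$ gives $Q\leq c_n$.

To prove \eqref{eq:lower}, fix $s$ and let $H=h(\cdot,s)$. For $m<t<s$, H\"older's inequality and Lemma~\ref{lem:flow}(i) give
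\[
\int_{\Sn}w(\theta,t)H^{-n-1}\,\ud\theta\geq\Bigl(\int_{\Sn}H^{-n}\,\ud\theta\Bigr)^{\frac{n+1}n}\bigl(nM(t)\bigr)^{-\frac1n}.
\]
Since $0\in K_m$, we have $\int_m^sw\,\ud t\leq H$. Integration in $t$ therefore yields
\[
|K_s^\circ|^{-1/n}\geq\int_m^sM^{-1/n}\,\ud t=n^{\frac{n+1}n}\int_m^s\frac{r'}{Q^{1/n}}\,\ud t,
\]
which is \eqref{eq:lower}.

Suppose now that $Q\equiv c_n$, so that $Y'=M'/c_n$. For almost every $s$ with $f(s)>0$, equality then holds in the first inequality of \eqref{eq:two} and in $\cI(K_s)\leq c_n$. Thus $K_s$ is an ellipsoid and
\begin{equation}\label{eq:equality}
\rho\,w^{n+1}=\frac{V'}{nM}\qquad\text{for almost every }\theta.
\end{equation}
By Lemma~\ref{lem:flow}(iii), $w_s/w=-M'/(nM)$ almost everywhere, including on $\{f=0\}$. Hence $w(\theta,s)=M(s)^{-1/n}\omega(\theta)$ for almost every $\theta$ and all $s$. Since $M>0$, there is a height $s_0$ at which \eqref{eq:equality} holds and $K_{s_0}=z+E$ with $E$ a centered ellipsoid. Now $\rho_E$ is a multiple of $h_E^{-n-1}$, so $\omega$ is a multiple of $h_E$. Integrating $w$ from $s_0$ gives $K_s=z+R(s)E$ for all $s>m$, and $v$ is affinely radial.
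\end{proof}

\section{Global classification}\label{sec:global}

\subsection{Solutions of infinite mass}

\begin{Proposition}\label{prop:rigid}
A coercive convex solution of \eqref{eq:main} with $\M_v(\R^n)=\infty$ is affinely radial.
\end{Proposition}

\begin{proof}
Translate a minimum point to the origin, and let $Q_\infty=\lim_{s\to\infty}Q(s)\in[0,c_n]$. Since $v$ is entire, $r(s)\to\infty$. Dividing \eqref{eq:lower} by $r(s)$ gives
\[
\limsup_{s\to\infty}\cP(K_s)\leq Q_\infty.
\]
Since $M(s)\to\infty$, dividing \eqref{eq:upper} by $M(s)$ gives
\[
Q_\infty\leq\limsup_{s\to\infty}\cI(K_s).
\]
Choose $s_j\to\infty$ realizing the last upper limit. By John's lemma, there are $T_j\in GL(n)$ such that $T_jK_{s_j}$ contains a unit ball and lies in $B_{2n}$. A subsequence converges to a convex body $K\ni0$. Fatou's lemma and the upper semicontinuity of $\cI$ give
\[
\cP(K)\leq Q_\infty\leq\cI(K).
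\]
In particular $0\in\operatorname{int}K$. By Lemma~\ref{lem:petty}, both inequalities are equalities and $K$ is an ellipsoid, so $Q_\infty=c_n$. As $Q$ is nonincreasing and at most $c_n$, it is identically $c_n$, and Theorem~\ref{thm:ineq} applies.
\end{proof}

\subsection{Solutions of finite mass}

Let $G$ be the group generated by permutations and sign changes of the coordinates.

\begin{Proposition}\label{prop:exist}
Suppose that $0<\int_T^\infty(1+|t|)^{n-1}f(t)\,\ud t<\infty$ for some $T\in\R$. For every $G$-invariant convex body $P$, equation \eqref{eq:main} has a coercive convex solution $v>T$ such that the closure of $\partial v(\R^n)$ is a dilate of $P$. If $P$ is not a ball, then $v$ is not affinely radial.
\end{Proposition}

\begin{proof}
Choose a Lebesgue point $m>T$ of $f$ with $f(m)>0$. A dilation of $x$ multiplies the right side of \eqref{eq:main} by any desired positive constant. We may therefore assume $m=0$ and $f(0)=1$, and it suffices to solve $\det D^2v=\lambda f(v)$ with $\min v=0$ for some $\lambda>0$.

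Let $v$ be any coercive convex function with $v(0)=\min v=0$. Let $\delta>0$, and let $g$ be a Borel function with $g(0)=0$. Then
\begin{align}
\int_{K_\delta}|g(v)|\,\ud x&\leq n|K_\delta|\sup_{0<t\leq\delta}\frac1t\int_0^t|g|,\label{eq:near}\\
\int_{\R^n\setminus K_\delta}|g(v)|\,\ud x&\leq n|K_\delta|\,\delta^{-n}\int_\delta^\infty t^{n-1}|g(t)|\,\ud t.\label{eq:far}
\end{align}
For \eqref{eq:near}, use $V'\leq nr(\delta)^{n-1}r'$ and write the nonincreasing function $r'$ as a superposition of indicators of intervals $(0,t)$. For \eqref{eq:far}, which does not involve $g(0)$, use $r(t)\leq t\,r(\delta)/\delta$ and $r'(t)\leq r(\delta)/\delta$ for $t\geq\delta$.

Fix $\delta$ so small that \eqref{eq:near} gives $\int_{K_\delta}|f(v)-1|\leq\frac12(2n)^{-n}|K_\delta|$ for all such $v$. By \eqref{eq:far}, $\int f(v)\leq C|K_\delta|$. The probability measure $\mu_v=f(v)\,\ud x/\int f(v)$ thus satisfies
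\begin{equation}\label{eq:conc}
\mu_v\bigl(\tfrac1{2n}K_\delta\bigr)\geq c_0,
\end{equation}
with $c_0>0$ independent of $v$.

For large $L$, let $\mathcal X$ be the set of $G$-invariant convex functions with $v(0)=0$, $v\leq h_P$, and $v\geq\delta$ on $\partial B_L$. It is a nonempty compact convex subset of $C(\R^n)$, with the topology of locally uniform convergence. Its elements are nonnegative and satisfy $v\geq\delta|x|/L$ outside $B_L$.

By McCann's theorem \cite{McCann95}, there is a convex function on $\operatorname{int}P$, unique up to a constant, whose gradient pushes the uniform probability measure on $P$ to $\mu_v$. Its Legendre transform, suitably normalized, is the unique convex function $\tilde v$ on $\R^n$ with
\[
\M_{\tilde v}=|P|\,\mu_v,\qquad\partial\tilde v(\R^n)\subset P,\qquad\tilde v(0)=0.
\]
For $v\in\mathcal X$, uniqueness shows that $\tilde v$ is $G$-invariant, and $0\leq\tilde v\leq h_P$. Suppose $\tilde v<\delta$ somewhere on $\partial B_L$. The convex hull of the $G$-orbit of that point contains $\overline{B_{L/n}}$, so all subgradients of $\tilde v$ on $\overline{B_{L/2n}}$ have length at most $2n\delta/L$. Since $K_\delta\subset\overline{B_L}$, \eqref{eq:conc} gives $c_0|P|\leq|B_1|(2n\delta/L)^n$. This is false for large $L$, so $\tilde v\in\mathcal X$.

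To prove that $v\mapsto\tilde v$ is continuous, take a small $\eta>0$ and a continuous, compactly supported $g_\eta$ with
\[
g_\eta=1\ \text{ on }[0,\eta],\qquad\int_\eta^\infty(1+t)^{n-1}|f-g_\eta|\,\ud t\leq\eta^2.
\]
The map $v\mapsto g_\eta(v)$ is continuous from $\mathcal X$ to $L^1(\R^n)$. By \eqref{eq:near}, \eqref{eq:far} and the Lebesgue point property, it converges to $v\mapsto f(v)$ uniformly on $\mathcal X$ as $\eta\to0$. Hence $\mu_v$ depends continuously on $v$. So does $\tilde v$, by compactness of $\mathcal X$, weak continuity of Monge--Amp\`ere measures, and uniqueness.

The Schauder--Tychonoff theorem gives a fixed point $v$. It solves $\det D^2v=\lambda f(v)$, and $\partial v(\R^n)$ has full measure in $P$. If $v$ is affinely radial, then $P$ is a $G$-invariant ellipsoid, hence a ball.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
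Let $v$ be a coercive solution. The set $\partial v(\R^n)$ lies between the convex set $\{v^*<\infty\}$ and its nonempty interior. It therefore has finite volume exactly when it is bounded, that is, when $v$ is globally Lipschitz.

Concavity of $r$ gives $V'(t)\leq Ct^{n-1}$ for large $t$. By \eqref{eq:M}, the mass is finite if \eqref{eq:div} fails. Conversely, if the mass is finite, then $v$ is Lipschitz and $r(t)\geq c(t-m)$. Concavity gives $r'\geq c$, so $V'(t)\geq c'(t-m)^{n-1}$, and
\[
0<\int_T^\infty(1+|t|)^{n-1}f(t)\,\ud t<\infty
\]
for $T>m$ close to $m$. In particular \eqref{eq:div} fails. This proves the last assertion of the theorem. If \eqref{eq:div} holds, Proposition~\ref{prop:rigid} applies to every coercive solution. If it fails, Proposition~\ref{prop:exist} applies with $P$ a cube.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:power}}]
Let $-n\leq q<n$ and $s>0$. For $q\geq0$, open convex subsets of $\{0<v\leq s\}$ have volume at most $C(n,q,s)$ by \cite[Lemma~2.5]{JTX}. For $q<0$ we have $\det D^2v\geq s^q$ on such sets, and the same lemma applies with exponent zero. An unbounded sublevel set with nonempty interior would contain a half-cylinder disjoint from the bounded set $\{v=0\}$, which contradicts this bound. Hence $v$ is coercive, and \eqref{eq:div} holds because $q\geq-n$. For $q<-n$, apply Proposition~\ref{prop:exist} with $T=1$.
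\end{proof}

\section{The endpoint exponent}\label{sec:endpoint}

Throughout this section, $v$ is as in Theorem~\ref{thm:endpoint}. We begin with positivity (compare \cite{Diaz}) and regularity.

\begin{Lemma}\label{lem:smooth}
The function $v$ is positive and smooth, and $D^2v>0$.
\end{Lemma}

\begin{proof}
If $v$ were affine on a line, then $\partial v(\R^n)$ would lie in a hyperplane and $v$ would vanish identically. So if $Z=\{v=0\}$ is nonempty, it contains no line and has an exposed point. Choose coordinates with $Z\cap\{x_n\leq0\}=\{0\}$. Given $\sigma>0$, take $\delta>0$ with $Z\cap\{x_n\leq\delta\}\subset B_\sigma$. As $\eta\downarrow0$, the convex sets $S_\eta=\{v\leq\eta(\delta-x_n)\}$ decrease to $Z\cap\{x_n\leq\delta\}$. For small $\eta$ they lie in $B_\sigma\cap\{x_n>-\delta\}$, so $v\leq2\eta\delta$ on $S_\eta$. Alexandrov's maximum principle at the origin gives
\[
(\eta\delta)^n\leq C\sigma^n\M_v(S_\eta)\leq C\sigma^{2n}(2\eta\delta)^n,
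\]
which is impossible for small $\sigma$. Thus $v>0$. Since $v$ is affine on no line, the contact set of each supporting plane has an extreme point. By Caffarelli \cite{Caf1,Caf2}, $v$ is strictly convex and $C^{2,\alpha}$, and Schauder theory gives the rest.
\end{proof}

\subsection{The level-set equation}

Suppose that $v$ is not coercive. Its sublevel sets then have a common recession direction, which we take to be $e_n$. By Lemma~\ref{lem:smooth}, $u=\log v$ satisfies $\partial_nu<0$ everywhere. Define the \emph{graph function} $\psi$ of $u$, on an open subset of $\R^{n-1}\times\R$, by $u(x',\psi(x',t))=t$.

We shall rescale $u$ to functions $\tilde u$ for which $\tilde v=e^{\tilde u/\eps}$ solves $\det D^2\tilde v=\eps^{-n-1}\tilde v^n$. This equation is $\mathcal G_\eps[\tilde u]=1$, where
\begin{equation}\label{eq:G}
\mathcal G_\eps[\varphi]=\eps\det\bigl(D^2\varphi+\eps^{-1}D\varphi\otimes D\varphi\bigr)=\eps\det D^2\varphi+\mathcal K\,|D\varphi|^{n+1}.
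\end{equation}
Here $\mathcal K$ is the Gauss curvature of the level set of $\varphi$, and the last term is zero where $D\varphi=0$.

If $\psi$ is the graph function of $\tilde u$, then $\Psi(x',s)=\psi(x',\eps\log s)$ describes the graph of $\tilde v$ seen from the $x_n$ direction. Comparing Gauss curvatures gives $D^2\Psi>0$ and $\det D^2\Psi=\eps^{-n-1}s^n|\Psi_s|^{n+2}$. Also
\begin{equation}\label{eq:N}
D^2\Psi=\Lambda N\Lambda,\qquad \Lambda=\begin{pmatrix}I&0\\0&\sqrt\eps/s\end{pmatrix},\qquad N=\begin{pmatrix}D_{x'}^2\psi&\sqrt\eps\,D_{x'}\psi_t\\ \sqrt\eps\,(D_{x'}\psi_t)^\top&\eps\psi_{tt}-\psi_t\end{pmatrix}.
\end{equation}
Hence
\begin{equation}\label{eq:eps}
\psi_t<0,\qquad N>0,\qquad\det N=(-\psi_t)^{n+2}.
\end{equation}
We call any smooth function satisfying \eqref{eq:eps} an \emph{$\eps$-solution}. The function
\[
\psi_0(x',t)=\tfrac12|x'|^2-t
\]
is an $\eps$-solution for every $\eps$. Given $\vartheta>0$, a positive definite matrix $S$ and an affine function $\ell$ on $\R^{n-1}$, set
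\begin{equation}\label{eq:rescale}
\hat\psi(x',t)=\frac{\psi(\vartheta Ux',\vartheta^2t)-\ell(\vartheta Ux')}{\mu\vartheta^2},\qquad\mu=(\det S)^{\frac1{n+1}},\quad U=\mu^{1/2}S^{-1/2}.
\end{equation}
Since $\det U=1/\mu$, this takes $\eps$-solutions to $\eps\vartheta^{-2}$-solutions. It takes $\ell+\frac12x'\cdot Sx'-\mu t$ to $\psi_0$. We write $\cC_\rho=\{|x'|<\rho,\ |t|<\rho^2\}$.

\subsection{Blow-down to the affine normal flow}

For a smooth uniformly convex body $C$, let $C_\tau$ be its evolution with inward normal speed $\mathcal K^{1/(n+1)}$. An ellipsoid $E$ shrinks to its center in time $c(n)|E|^{2/(n+1)}$. For an open convex set $\Omega$, let $\cF_\tau\Omega$ be the union of the sets $\operatorname{int}C_\tau$ over all such $C\subset\Omega$. Define the arrival time
\[
a(x)=\sup\{\tau:x\in\cF_\tau\Omega\}\in(0,\infty],\qquad x\in\Omega.
\]
We use the following results of Loftin--Tsui \cite{LT,LT2}.
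\begin{enumerate}
\item[(A)] If $\Omega$ is unbounded and contains no line, then $\partial\cF_\tau\Omega$, $\tau>0$, is a smooth solution of the flow with positive Gauss curvature. It is the locally smooth limit of the compact flows of an exhaustion of $\Omega$.
\item[(B)] If $\Omega_k$, $k\geq0$, are such sets and $\cF_1\Omega_{k+1}=\Omega_k$, then the ancient flow they generate is a translating elliptic paraboloid.
\end{enumerate}
By (A), $a$ is continuous. It is smooth where it is finite, and there its level sets satisfy $\mathcal K|Da|^{n+1}=1$.

The proof of (B) uses the cubic form and requires $n\geq3$ (see \cite{Ivaki}), so we give the argument for $n=2$. Write the curves as convex graphs and parametrize them by their slope $y$. The vertical speed $w(y,\tau)>0$ satisfies $w_\tau=\frac13w^4w_{yy}$, and the arclength element is $\sqrt{1+y^2}\,w^{-3}\ud y$. For compact flows, $\tau^{1/4}w$ is nondecreasing in $\tau$ by the Harnack inequality \cite{Andrews}. This passes to the limit in (A). For an ancient flow it gives $w_\tau\geq0$, so $w$ is convex in $y$. If $w_y\neq0$ at some point, then $w$ grows at least linearly on one side of it, and that end of the curve has finite length, which is impossible. Hence $w$ is constant, and (B) follows.

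\begin{Proposition}\label{prop:blowdown}
Suppose that $\partial_nu<0$, $u(0)=0$ and $D_{x'}u(0)=0$, and let $\psi$ be the graph function of $u$. There are $\eps_j\to0$, $\alpha_j>0$ and $\eps_j$-solutions $\psi_j$ in $\cC_1$ such that $\psi_j\to\psi_0$ uniformly and $\psi_j(0,t)=\alpha_j\psi(0,t/\eps_j)$.
\end{Proposition}

\begin{proof}
By strict convexity, $\{u\leq0\}\cap\{x_n\leq0\}=\{0\}$. The slices $D_j=\{x':u(x',j)\leq0\}$ are therefore convex bodies. They contain the origin and increase with $j$. Choose $T_j\in GL(n-1)$ such that $T_jD_j$ contains a unit ball and lies in $\{|x'|\leq2n\}$, and set
\[
A_j=\operatorname{diag}(T_j,1/j),\qquad\eps_j=|\det A_j|^{2/(n+1)},\qquad u_j=\eps_j\,u\circ A_j^{-1}.
\]
Then $\eps_j\to0$ and $\mathcal G_{\eps_j}[u_j]=1$. Along a subsequence, for each integer $k\geq0$, the sets $\{u_j\leq k\}$ converge locally in Hausdorff distance to the closure of a nonempty open convex set $\Omega_k$ with recession direction $e_n$. Moreover, $0\in\partial\Omega_0$, $\Omega_0\subset\{x_n>0\}$, and $\Omega_0\cap\{x_n<1\}$ is bounded. Thus $\Omega_0$ contains no line. Fix $k$, write $\Omega=\Omega_k$, and let $a$ be its arrival time.

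\emph{Step 1: $\limsup u_j\leq k-a$ in $\Omega$.}
Let $C\subset\Omega$ be smooth and uniformly convex, let $a_C$ be its arrival time, and let $T$ be less than its extinction time. Take a smooth function $g$ with $g(0)=0$ and $-\kappa\leq g'\leq0$, where $\kappa<1$, that is constant on a neighborhood of $[T,\infty)$. Then $\varphi=g(a_C)$ is smooth on $C$, and \eqref{eq:G} gives
\[
\mathcal G_{\eps_j}[\varphi]\leq\kappa^{n+1}+O(\eps_j)<1
\]
for large $j$. At an interior maximum of $u_j-\varphi$ we would have
\[
0<D^2u_j+\eps_j^{-1}Du_j\otimes Du_j\leq D^2\varphi+\eps_j^{-1}D\varphi\otimes D\varphi,
\]
and hence $\mathcal G_{\eps_j}[\varphi]\geq1$. The maximum is therefore on $\partial C$, where $u_j\leq k$ for large $j$. Thus $u_j\leq k+g(T)$ on $C_T$. Since $g(T)$ can be chosen arbitrarily close to $-T$, the claim follows.

If $\Omega$ contained a line, each of its points would be the center of ellipsoids in $\Omega$ of arbitrarily large volume. Then $a\equiv\infty$ and Step 1 would give $\Omega\subset\Omega_0$, a contradiction. So (A) applies to $\Omega$.

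\emph{Step 2: $\liminf u_j\geq k-a$ in $\Omega$.}
For this step, translate so that $0\in\Omega$. Since $\Omega$ contains no line, there is an affine function $\ell$ with $\partial_n\ell=1$ that is proper and at least $1$ on $\overline\Omega$. For small $\eta>0$, put $D=(1-\eta)^{-1}\overline\Omega$, and define an affine map $\Sigma$ by
\[
\Sigma\Bigl(\frac x{1-\eta}\Bigr)=(1-\eta)x+\eta\,\ell(x)e_n.
\]
Its determinant is $(1-\eta)^{2n-1}$, and it tends to the identity as $\eta\to0$.

The set $\Omega$ contains a half-cylinder around $\R_+e_n$. So for $x\in\overline\Omega$, it contains an ellipsoid $E_x$ with center $\ell(x)e_n$ and volume at least $c\,\ell(x)$. It then contains $(1-\eta)x+\eta E_x$ as well. Hence $\Sigma(D)\subset\Omega$, and $\tilde a=a\circ\Sigma$ tends to infinity as $|x|\to\infty$ in $D$. For each $T$, the set $D_T=D\cap\{\tilde a\leq T\}$ is thus compact, and $\tilde a$ is smooth near it.

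Let $\kappa=(1-\eta)^{-4}$ and $\varphi=k-\kappa\tilde a$. On $D_T$,
\[
\mathcal G_{\eps_j}[\varphi]=\kappa^{n+1}(\det\Sigma)^2+O(\eps_j)=(1-\eta)^{-6}+O(\eps_j).
\]
The level sets of $\varphi$ have positive curvature. So for large $j$, the function $b_j=e^{\varphi/\eps_j}$ satisfies $D^2b_j>0$ and $\det D^2b_j>\eps_j^{-n-1}b_j^n$ on $D_T$. We claim that
\begin{equation}\label{eq:barrier}
b_j-e^{(k-\kappa T)/\eps_j}\leq v_j:=e^{u_j/\eps_j}\qquad\text{on }D_T.
\end{equation}
This is clear where $\tilde a=T$. It holds on $D_T\cap\partial D$ for large $j$, because that compact set is disjoint from $\overline\Omega$, so that $u_j>k$ on it. If \eqref{eq:barrier} failed, then at an interior maximum of $b_j-v_j$ we would have both $v_j<b_j$ and $D^2v_j\geq D^2b_j$. This contradicts $\det D^2v_j=\eps_j^{-n-1}v_j^n$.

By \eqref{eq:barrier}, $\liminf u_j\geq k-\kappa\tilde a$ on $D\cap\{\tilde a<T\}$. Letting $T\to\infty$ and $\eta\to0$ completes the step.

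\emph{Step 3: the limit.}
By Steps 1 and 2 and convexity, $\{u_j\leq k-\tau\}$ converges locally to the closure of $\cF_\tau\Omega_k$ for every $\tau>0$. In particular $\cF_1\Omega_{k+1}=\Omega_k$, and (B) applies. The paraboloid $\partial\Omega_0$ has axis $e_n$ and is tangent to $\{x_n=0\}$ at the origin. Hence, for some $S>0$ and every $t\in\R$,
\[
\{u_j\leq t\}\longrightarrow\Bigl\{x_n\geq\tfrac12x'\cdot Sx'-(\det S)^{\frac1{n+1}}t\Bigr\}.
\]
The graph functions of the $u_j$ are thus defined on any given compact set for large $j$. They are convex in $x'$ and monotone in $t$, so they converge locally uniformly. Rescaling them by \eqref{eq:rescale} with $\vartheta=1$ and $\ell=0$ gives the functions $\psi_j$.
\end{proof}

\subsection{Improvement of flatness}

\begin{Proposition}\label{prop:flat}
There are $\eps_0,\delta_0,\vartheta\in(0,1)$, depending only on $n$, with the following property. Let $\psi$ be an $\eps$-solution in $\cC_1$ with $|\psi-\psi_0|\leq\delta$, where $\eps\leq\eps_0$ and $0<\delta\leq\delta_0$. Then, for some $S$ and $\ell$, the function $\hat\psi$ in \eqref{eq:rescale} is defined in $\cC_1$ and satisfies $|\hat\psi-\psi_0|\leq\delta/2$ there.
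\end{Proposition}

\begin{proof}
We write $x$ for $x'$. The constant $\vartheta$ is chosen in Step 5 and depends only on $n$. Suppose the statement fails along a sequence with $\eps,\delta\to0$, whose index we omit. Put
\[
\phi=\psi-\psi_0,\qquad L_\eps=\Delta_x+\eps\,\partial_t^2+(n+1)\partial_t.
\]
After passing to a subsequence, $\phi/\delta$ converges weakly-$*$ in $L^\infty(\cC_1)$ to a function $H$ with $|H|\leq1$.

\emph{Step 1: $\phi$ is a subsolution.}
By \eqref{eq:eps} and the arithmetic--geometric mean inequality,
\[
n+\Delta\phi+\eps\phi_{tt}-\phi_t=\operatorname{tr}N\geq n(1-\phi_t)^{\frac{n+2}n}\geq n-(n+2)\phi_t.
\]
That is, $L_\eps\phi\geq0$.

\emph{Step 2: a supersolution below $\phi$.}
Let $c_\eps(z)=\eps(e^{z/\eps}-1)-z$, and define
\[
\uphi(y,\tau)=\inf_{(x,t)\in\cC_1}\Bigl\{\phi(x,t)+\tfrac12|x-y|^2+c_\eps(t-\tau)\Bigr\}.
\]
For $\eps\leq1$ we have $c_\eps\geq c_1\geq0$, and $c_1$ is convex and vanishes only at $0$. Thus $-\delta\leq\uphi\leq\phi$. Fix a cylinder $\cC\Subset\cC_1$, the product of a ball and an interval. Far along the sequence, for $(y,\tau)$ near $\overline\cC$, the infimum is attained at an interior point $(x,t)=Z(y,\tau)$. Moreover, $Z$ tends uniformly to the identity, and $\uphi\geq\phi\circ Z$.

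Let $\Psi^*$ be the Legendre transform of the convex function $\Psi(x,s)=\psi(x,\eps\log s)$. Expanding the definition of $\uphi$ gives
\[
\uphi(y,\tau)=\tfrac12|y|^2+\tau-\eps-\chi(y,\tau),\qquad\chi(y,\tau)=\Psi^*\bigl(y,-\eps e^{-\tau/\eps}\bigr).
\]
Since $D^2\Psi>0$, the function $\chi$ is smooth on $\cC$, and $Z$ is smooth and injective. The conditions for a minimum are
\[
x=D_y\chi,\qquad w:=\chi_\tau=e^{(t-\tau)/\eps}=-\psi_t(x,t).
\]
From $D^2\Psi^*=(D^2\Psi)^{-1}$ and \eqref{eq:N} we obtain
\[
\tilde N:=\begin{pmatrix}D_y^2\chi&\sqrt\eps\,D_y\chi_\tau\\ \sqrt\eps\,(D_y\chi_\tau)^\top&\eps\chi_{\tau\tau}+\chi_\tau\end{pmatrix}=\begin{pmatrix}I&0\\0&w\end{pmatrix}N^{-1}\begin{pmatrix}I&0\\0&w\end{pmatrix}.
\]
So $\tilde N>0$ and $\det\tilde N=w^{-n}$. As $w=1-\uphi_\tau$,
\[
n-\Delta\uphi-\eps\uphi_{\tau\tau}-\uphi_\tau=\operatorname{tr}\tilde N\geq\frac nw\geq n+n\uphi_\tau.
\]
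That is, $L_\eps\uphi\leq0$ in $\cC$. Finally, $Z=(D_y\chi,\ \tau+\eps\log\chi_\tau)$ has Jacobian $w^{-1}\det\tilde N=w^{-n-1}$.

\emph{Step 3: $\uphi/\delta$ also converges weakly-$*$ to $H$.}
We have
\[
\int_\cC w^{-n-1}=|Z(\cC)|\leq|\cC|+o(1),\qquad\int_\cC(w-1)=-\int_\cC\uphi_\tau=O(\delta).
\]
The function $F(w)=w^{-n-1}-1+(n+1)(w-1)$ is nonnegative, so $\int_\cC F(w)\to0$. For each $\eta>0$ there is $C_\eta$ with $|w^{-n-1}-1|\leq\eta+C_\eta F(w)$ for all $w>0$. Hence $w^{-n-1}\to1$ in $L^1(\cC)$. It follows that the symmetric difference of $Z(\cC)$ and $\cC$ has measure $o(1)$, and
\[
\int_\cC\uphi\geq\int_\cC\phi\circ Z=\int_\cC(\phi\circ Z)\,w^{-n-1}+o(\delta)=\int_{Z(\cC)}\phi+o(\delta)=\int_\cC\phi+o(\delta).
\]
Together with $\uphi\leq\phi$, this gives $(\phi-\uphi)/\delta\to0$ in $L^1(\cC)$. By Steps 1 and 2, $\Delta H+(n+1)H_t=0$ in distributions, so $H$ is smooth in $\cC_1$.

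\emph{Step 4: $\phi/\delta\to H$ locally uniformly.}
Let $z_\eps\to z\in\cC$. Let $X_\sigma$ be the Brownian motion with drift generated by $L_\eps$, started at $z_\eps$. Put $g=\phi/\delta$. Since $L_\eps g\geq0$ and $|g|\leq1$, Dynkin's formula gives, for $\sigma_0<\sigma<2\sigma_0$,
\[
g(z_\eps)\leq\mathbb E\bigl[(g\mathbf 1_\cC)(X_\sigma)\bigr]+2p,
\]
where $p$ is the probability of leaving $\cC$ before time $2\sigma_0$. As $\sigma_0\to0$, $p$ tends to zero uniformly along the tail of the sequence.

Average over $\sigma\in(\sigma_0,2\sigma_0)$. The averaged law of $X_\sigma-z_\eps$ has a density $k_\eps$. As $\eps\to0$, it converges almost everywhere to the probability density
\[
k_0(x,t)=\frac{G_{t/(n+1)}(x)}{(n+1)\sigma_0}\,\mathbf 1_{\{\sigma_0<t/(n+1)<2\sigma_0\}},
\]
where $G_\sigma$ is the heat kernel on $\R^{n-1}$. By Scheff\'e's lemma, the convergence holds in $L^1$. Weak-$*$ convergence of $g$ now gives
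\[
\limsup g(z_\eps)\leq\int_\cC k_0(\zeta-z)H(\zeta)\,\ud\zeta+2\limsup p.
\]
The right side tends to $H(z)$ as $\sigma_0\to0$. The same argument for the subsolution $-\uphi/\delta$ gives $\liminf\uphi(z_\eps)/\delta\geq H(z)$. Since $\uphi\leq\phi$, the claim follows.

\emph{Step 5: conclusion.}
Interior estimates for the heat equation give a constant $C_0(n)$ and a polynomial
\[
p_2(x,t)=\ell_0(x)+\tfrac12x\cdot Bx+\beta t,\qquad\operatorname{tr}B+(n+1)\beta=0,
\]
with $\ell_0$ affine, such that $|H-p_2|\leq C_0\vartheta^3$ in $\cC_{2\vartheta}$ for all $\vartheta\leq1/4$. Fix such a $\vartheta$ with $C_0\vartheta\leq1/4$. Take $\ell=\delta\ell_0$ and $S=I+\delta B$. Then $\mu=1-\delta\beta+O(\delta^2)$, so
\[
\bigl|\psi-\ell-\tfrac12x\cdot Sx+\mu t\bigr|\leq\bigl(C_0\vartheta^3+o(1)\bigr)\delta\qquad\text{in }\cC_{2\vartheta}.
\]
Since $U\to I$ and $\mu\to1$, we get $|\hat\psi-\psi_0|\leq(\frac14+o(1))\delta$ in $\cC_1$. This contradicts the choice of the sequence.
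\end{proof}

\subsection{Proof of Theorem~\ref{thm:endpoint}}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:endpoint}}]
If $v$ is coercive, it is affinely radial by Theorem~\ref{thm:main}. By Lemma~\ref{lem:smooth}, its profile solves the equation in \eqref{eq:radial} with a positive initial value. The $n$th root of the right side of that equation is an $L^n$ norm of $\Phi$, bounded by $r\sup_{[0,r]}|\Phi|$. Picard iteration therefore gives global existence and uniqueness. By homogeneity, the profile is $a\Phi$.

Suppose that $v$ is not coercive, and arrange that $u=\log v$ satisfies $\partial_nu<0$. Fix any point. After a translation, a shear fixing $e_n$, and the addition of a constant to $u$, we may assume that this point is the origin and that Proposition~\ref{prop:blowdown} applies. Let $\psi_j$ be the resulting functions, with $|\psi_j-\psi_0|\leq\delta_j\to0$.

For large $j$, apply Proposition~\ref{prop:flat} repeatedly to $\psi_j$ until the parameter first exceeds $\eps_0$. This produces $\hat\eps_j\in(\eps_0,\eps_0\vartheta^{-2}]$ and an $\hat\eps_j$-solution within $\delta_j$ of $\psi_0$ in $\cC_1$. By \eqref{eq:rescale}, its restriction to $x'=0$ has the form $\hat\alpha_j\psi(0,t/\hat\eps_j)+\gamma_j$ with constants $\hat\alpha_j,\gamma_j$. Thus
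\[
\bigl|\hat\alpha_j\psi(0,t)+\gamma_j+\hat\eps_jt\bigr|\leq\delta_j\qquad\text{for }|t|<\vartheta^2/\eps_0.
\]
On this interval, the function $t$ is therefore a uniform limit of linear combinations of $1$ and $\psi(0,\cdot)$. It lies in their span, so $\psi(0,\cdot)$ is affine there. Hence $\partial_n^2u(0)=0$. The point was arbitrary, so $\partial_n^2u\equiv0$.

It follows that $\psi(x',t)=\gamma(x')-\mu(x')t$ on all of $\R^{n-1}\times\R$, with $\mu>0$. This function is convex in $x'$ for every $t$. Letting $t\to\pm\infty$ shows that $\mu$ is affine, and being positive, it is constant. Equation \eqref{eq:eps} becomes $\det D^2\gamma=\mu^{n+1}$ in $\R^{n-1}$. By the J\"orgens--Calabi--Pogorelov theorem, which is trivial when $n=2$, $\gamma$ is a quadratic polynomial. Thus
\[
\log v=\frac{\gamma(x')-x_n}\mu=\tfrac12|Bx'|^2-\Bigl(\frac{x_n}\mu-\ell(x')\Bigr)
\]
with $\ell$ affine and $|\det B|=\mu$. The map $x\mapsto(Bx',\,x_n/\mu-\ell(x'))$ preserves volume and brings $v$ to the second form in the theorem.
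\end{proof}

\end{document}
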